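# A study of the formal principle for free submanifolds of projective manifolds

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Two points of algebraic varieties whose complete local rings are isomorphic have a common étale neighbourhood (Artin [2]). The analogous assertion for compact submanifolds, in holomorphic or in étale form, is called the *formal principle*. Its holomorphic form holds when the normal bundle is negative or positive (Grauert [8], Commichau–Grauert [4], Hirschowitz [10]). It fails for certain elliptic curves in surfaces (Arnold [1]), even projective ones (Filip–Tosatti [6]). Hirschowitz conjectured that it holds for every *free* submanifold, that is, one which moves in all normal directions. Hwang [12] proved this for a *general* deformation of the submanifold, under a separation hypothesis.

Here we settle the question for pairs of projective manifolds, with no genericity assumption. We carry over to families of submanifolds the method by which Merker [17] treats formal CR maps: reflection identities, propagation of jets along the chains of two foliations, and approximation. It shows that a formal map is always algebraic over the formal first integrals of the family. It follows that *formal equivalence implies étale equivalence for all free submanifolds of codimension at most two*, and in any codimension when the first integrals define an equidimensional map. In general, however, these first integrals can encode linear differential equations. We deduce that *Hirschowitz's conjecture fails for free rational curves in projective rational manifolds defined over $\mathbb Q$*.

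## §2. First integrals and formal equivalences of embeddings

### 2.1. First integrals

An *algebraic manifold* is a smooth quasi-projective complex variety. Let $A$ be a connected projective submanifold of positive dimension of an algebraic manifold $X$. A *formal map* $f:\widehat X_A\to Y$ is a compatible system of morphisms from the infinitesimal neighbourhoods of $A$. A holomorphic map is *Nash* if its graph lies in an algebraic variety of the same dimension.

Two embeddings $(X,A)$ and $(X',A')$ are *formally*, *holomorphically* or *algebraically equivalent* if there is, respectively, an isomorphism $\widehat X_A\to\widehat X'_{A'}$, a biholomorphism of germs $(X,A)\to(X',A')$, or a Nash biholomorphism of germs. In the last case, normalizing the Zariski closure of the graph produces a common étale neighbourhood of $A$ and $A'$.

We call $A$ *free* if its normal bundle is globally generated and the Hilbert scheme is smooth at $0=[A]$. The universal family over a neighbourhood $K$ of $0$ then gives two maps
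$$K\xleftarrow{\ \rho\ }U\xrightarrow{\ \mu\ }X,$$
both submersive along $U_0=\rho^{-1}(0)\simeq A$. Fix $o\in U_0$ and Nash coordinates $u=(u_1,\dots,u_n)$ of $U$ centred at $o$.

Let $d$ be the generic rank of the Lie algebra generated by the sections of $\ker d\rho$ and $\ker d\mu$, and put $c=n-d$. The rank may drop at $o$. A *first integral* is a function killed by these vector fields. We write $\widehat{\mathcal C}\subset\operatorname{Frac}\mathbb C[[u]]$ for the field of formal meromorphic first integrals.

**Theorem 2.2.** *Let $A\subset X$ be free, and let $f:\widehat X_A\to Y$ be a formal map to an algebraic manifold. In Nash coordinates on $X$ and $Y$, all components of all the series $(\partial^\nu f)\circ\mu$ are algebraic over the field $\widehat{\mathcal C}(u)$.*

*Applications.* The first is an approximation theorem.

**Theorem 2.3.** *Let $A\subset X$ be free. Assume one of the following:*

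**(a)** *there is a Nash germ $\pi:(U,o)\to(\mathbb C^c,0)$ whose components are first integrals and whose zero set has codimension $c$;*

**(b)** $c\le1$;

**(c)** $\operatorname{codim}_XA\le2$.

*Then for every formal map $f:\widehat X_A\to Y$ to an algebraic manifold and every $N$, there is a Nash map $F$ from a neighbourhood of $A$ to $Y$ which agrees with $f$ on the $N$-th infinitesimal neighbourhood.*

If $f$ is a formal equivalence and $N\ge1$, then $F$ maps $A$ isomorphically onto $A'$ and $dF$ is invertible along $A$. Hence:

**Corollary 2.4.** *Under (a), (b) or (c), every embedding in an algebraic manifold which is formally equivalent to $(X,A)$ is algebraically equivalent to it. This applies to all free submanifolds of projective threefolds.*

Some hypothesis is necessary.

**Theorem 2.5.** *There exist smooth projective rational varieties $X,X'$ of dimension $16$ over $\mathbb Q$, with smooth rational curves $A,A'$ of normal bundle $\mathcal O(3)\oplus\mathcal O^{14}$, such that:*

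**(1)** *$(X,A)$ and $(X',A')$ are formally but not holomorphically equivalent.*

*There is a second pair of the same kind such that:*

**(2)** *$(X,A)$ and $(X',A')$ are holomorphically but not algebraically equivalent.*

*Moreover:*

**(3)** *no algorithm decides whether two free rational curves in algebraic manifolds, given by charts over $\mathbb Q$, are formally equivalent.*

*Remarks.* **(i)** A smooth rational curve with globally generated normal bundle is free, since $H^1$ of that bundle vanishes. Thus (1) contradicts Hirschowitz's conjecture as stated in [12, Conjecture 1.3].

**(ii)** The least codimension in which (1) or (2) occurs lies between $3$ and $15$. We do not determine it.

*Comparison with earlier results.* Algebraic equivalence for ample normal bundles is due to Gieseker [7]. The theorems of [11, 12, 13] allow non-algebraic manifolds, but concern general members of a family and give holomorphic equivalence. Hwang and Mok [14] used chains of rational curves to algebraize *convergent* maps between Fano manifolds of Picard number one. Filip and Tosatti [6] gave the first counterexamples to the projective formal principle of Pereira and Thom [20]. Their curves are elliptic and are not free.

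*Sources of the method.* Sections 4, 5 and 7 follow the scheme of [17], with $U$ in place of the complexified CR manifold. Segre chains go back to Baouendi, Ebenfelt and Rothschild [3]. The use of algebraic dependence in place of convergence comes from Meylan, Mir and Zaitsev [18]. Its combination with nested approximation comes from Mir [19], who treats CR orbits of constant dimension. The idea of hiding a divergent differential equation at a point where the chains degenerate is that of Kossovskiy and Shafikov [15]. Our algebraic realization of it rests on Roberts' counterexample to Hilbert's fourteenth problem [22]. The equation used for (3) is taken from Denef and Lipshitz [5].

## §3. Notation and preliminaries

### 3.1. Algebraic series

We write $\mathbb C\langle u\rangle$ for the ring of algebraic power series, or Nash germs. It is the henselization of $\mathbb C[u]$ at the origin. It is stable under differentiation and composition, and it satisfies the implicit function theorem. A *Nash function* of finitely many formal series is the result of substituting them in a Nash germ centred at their values at the origin. We put
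$$\mathbb K=\operatorname{Frac}\mathbb C\langle u\rangle,\qquad\widehat{\mathbb K}=\operatorname{Frac}\mathbb C[[u]],\qquad\mathcal C=\widehat{\mathcal C}\cap\mathbb K.$$

**Theorem 3.2** (Popescu [21]; see also [23]).

**(1)** *If $\mathcal R$ is an excellent Henselian local ring, every solution in $\widehat{\mathcal R}$ of a finite polynomial system over $\mathcal R$ is a limit of solutions in $\mathcal R$.*

**(2)** *If a finite Nash system $G(b,u,\lambda,w)=0$ has a formal solution $\lambda=\Lambda(b)$, $w=W(b,u)$, then it has algebraic solutions $\Lambda^*(b)$, $W^*(b,u)$ agreeing with it to any prescribed order.*

### 3.3. Chains

At $o$, choose Nash coordinates $u=(z,k)$ in which $\rho=k$, and Nash coordinates $(x,y)$ in which $\mu=x$. Let $L_1,\dots,L_s$ be the fields $\partial/\partial z_i$ of the first system together with the fields $\partial/\partial y_j$ of the second. They are independent at $o$, because $\mu$ embeds $U_0$, and $s=n-\operatorname{codim}A$. They generate a Lie algebra $\mathfrak L$ of generic rank $d$.

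Their flows are translations in Nash coordinates. Therefore every *chain*
$$\Gamma(t,u)=\exp(t_NL_{i_N})\circ\cdots\circ\exp(t_1L_{i_1})(u)$$
is a Nash germ, and $\Gamma(0,u)=u$.

**Lemma 3.4.** *For every chain, $\partial\Gamma/\partial t$ has generic rank at most $d$. If $\Gamma$ maximizes this rank, there are derivations $\widetilde L_i=\sum_ja_{ij}\partial_{t_j}$, with $a_{ij}\in\operatorname{Frac}\mathbb C\langle t,u\rangle$, such that*
$$\widetilde L_i(h\circ\Gamma)=(L_ih)\circ\Gamma\qquad\text{for all }h\in\mathbb C[[u]].\tag{3.5}$$

*Proof.* Near a point where $\mathfrak L$ has rank $d$, the Frobenius theorem confines $t\mapsto\Gamma(t,u)$, for small $t$, to a leaf of dimension $d$. This gives the bound.

Now suppose the rank is maximal. At $t'=0$, the Jacobian in $(t,t')$ of the longer chain $\exp(t'L_i)\circ\Gamma$ has columns $\partial\Gamma/\partial t_j$ and $L_i\circ\Gamma$. By maximality, $L_i\circ\Gamma=\sum_ja_{ij}\,\partial\Gamma/\partial t_j$. The chain rule gives (3.5). ∎

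## §4. Reflection identities and jets along chains

Let $g$ be a formal map from $U$, along $U_0$, to an algebraic manifold $V$. Its restrictions to the infinitesimal neighbourhoods are algebraic, by GAGA. Since $\rho$ is flat and projective, the morphisms from its fibres to $V$ are represented by a scheme $H$, locally of finite type over $K$ [9]. Let $h_0\in H$ be the point $g|_{U_0}$.

Choose functions $\eta_1,\dots,\eta_M$ vanishing at $h_0$ which give a basis of the cotangent space of the fibre $H_0$. Then $(k,\eta)$ is unramified at $h_0$, so the henselized local ring of $H$ is a quotient $\mathbb C\langle k,\eta\rangle/I$. Near $(o,h_0)$, the universal morphism is represented in coordinates by algebraic series $E(z,k,\eta)$.

The infinitesimal neighbourhoods of $U_0$ are the inverse images of those of $0\in K$. Hence $g$ amounts to a formal section $\eta=\sigma(k)$ of $H$:
$$\sigma(0)=0,\qquad I(k,\sigma(k))=0,\qquad g(z,k)=E(z,k,\sigma(k)).\tag{4.1}$$
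This identity passes from a member of the family to its points. The next one goes in the opposite direction. Together they take the place of the conjugate reflection identities of [17].

**Lemma 4.2.** *For some $r$, the series $\sigma(k)$ is a Nash function of $z$, $k$ and $(\partial_z^\nu g(z,k))_{|\nu|\le r}$.*

*Proof.* A nonzero vector $e\in\mathbb C^M$ is a nonzero tangent vector of $H_0$, that is, a nonzero section of $(g|_{U_0})^*TV$. Its local expression is $\partial_\eta E(z,0,0)\,e$. Since $U_0$ is connected, this germ is not zero.

Consequently, for large $r$, the map $\eta\mapsto(\partial_z^\nu E(0,0,\eta))_{|\nu|\le r}$ is an immersion at $0$. Select $M$ of the equations $\partial_z^\nu g=(\partial_z^\nu E)(z,k,\sigma)$ with invertible Jacobian in $\sigma$, and apply the implicit function theorem. ∎

Let $J_l(u)$ be the collection of the series $(\partial^\nu f)\circ\mu$, $|\nu|\le l$.

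**Lemma 4.3.** *For every chain $\Gamma$ and every $l$, there is $r$ such that $J_l(\Gamma(t,u))$ is a Nash function of $t$, $u$ and $J_r(u)$. In particular, its components are algebraic over $\widehat{\mathbb K}(t)$.*

*Proof.* By induction on the length of the chain, it suffices to treat a single flow, for all $l$. The flow of $\partial/\partial y_j$ leaves $J_l$ unchanged.

For the flow of $\partial/\partial z_i$, let $V$ be the manifold of $l$-jets of maps from $X$ to $Y$. It is affine over $X\times Y$, hence quasi-projective. Take $g=(j^lf)\circ\mu$. By (4.1),
$$g(z+te_i,k)=E(z+te_i,k,\sigma(k)).$$
By Lemma 4.2 and the chain rule, $\sigma(k)$ is a Nash function of $u$ and some $J_r(u)$. This proves the first assertion.

A Nash function of $t$ and of elements of $\mathbb C[[u]]$ lies in the henselization of $\mathbb C[[u]][t]$ at the origin. This gives the second assertion. ∎

## §5. Descent from chains to first integrals

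Fix a chain $\Gamma$ of maximal rank.

**Lemma 5.1.** *Let $h_1,\dots,h_e\in\mathbb C[[u]]$. If the $h_i\circ\Gamma$ are algebraically dependent over $\widehat{\mathbb K}$, then the $h_i$ are algebraically dependent over $\widehat{\mathcal C}$. The same holds with $\mathbb C\langle u\rangle$, $\mathbb K$, $\mathcal C$.*

*Proof.* Write the relation as $\lambda(u)\cdot(\mathbf m\circ\Gamma)=0$, where $\mathbf m$ is a vector of distinct monomials in the $h_i$ and $\lambda\ne0$ has entries in $\mathbb C[[u]]$. The derivations $\widetilde L_i$ kill $\lambda(u)$. Apply them repeatedly, use (3.5), and put $t=0$. We obtain
$$\lambda\cdot L_{i_1}\cdots L_{i_j}\mathbf m=0\qquad\text{for all }j\ge0\text{ and all }i_1,\dots,i_j.$$
So these vectors span a proper $\widehat{\mathbb K}$-subspace $W$, which is stable under the entrywise action of the $L_i$.

Take the reduced echelon basis of $W$. The image of a basis vector under $L_i$ lies in $W$ and has zero entries at all pivots, so it is zero. The basis therefore has entries in $\widehat{\mathcal C}$. Hence some nonzero vector over $\widehat{\mathcal C}$ annihilates $W$, and in particular $\mathbf m$. The Nash case is identical. ∎

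*Proof of Theorem 2.2.* Number the coordinates so that the matrix $(Lu_i)_{L\in\mathfrak L,\,i\le d}$ has rank $d$. The $\widehat{\mathbb K}$-span of $\mathfrak L$ then contains derivations dual to $u_1,\dots,u_d$. These kill $\widehat{\mathcal C}$, so $u_1,\dots,u_d$ are algebraically independent over $\widehat{\mathcal C}$.

Let $h$ be a component of $J_l$. By Lemma 4.3, the $d+1$ series
$$u_1\circ\Gamma,\ \dots,\ u_d\circ\Gamma,\ h\circ\Gamma$$
lie in a finite extension of $\widehat{\mathbb K}(t)$. By Lemma 3.4, their Jacobian in $t$ has rank at most $d$. The Jacobian criterion shows that they are algebraically dependent over $\widehat{\mathbb K}$. By Lemma 5.1, $h$ is algebraic over $\widehat{\mathcal C}(u_1,\dots,u_d)$. ∎

The same argument over $\mathbb K$, with $h=u_j$, shows that every coordinate is algebraic over $\mathcal C(u_1,\dots,u_d)$. Therefore
$$\operatorname{tr.deg}_{\mathbb C}\mathcal C\ge c.\tag{5.2}$$

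## §6. Determination of the formal first integrals

For a linear subspace $T\subset\mathbb C^n$, let $\mathcal O_T$ be the localization of $\mathbb C[[u]]$ at the ideal of $T$.

**Lemma 6.1.** *Suppose that $\pi_1,\dots,\pi_c\in\widehat{\mathcal C}\cap\mathcal O_T$, and that $d\pi_1\wedge\dots\wedge d\pi_c$ has nonzero pull-back to $T$. Then any $h\in\widehat{\mathcal C}\cap\mathcal O_T$ which vanishes on $T$ is zero.*

*Proof.* Take linear coordinates $(\tau,\nu)$ with $T=\{\nu=0\}$. Some $c\times c$ minor of $\partial\pi/\partial\tau$ is a unit of $\mathcal O_T$. So there are fields
$$\xi_j=\partial_{\nu_j}+\sum_ia_{ij}\partial_{\tau_i},\qquad a_{ij}\in\mathcal O_T,$$
which kill $\pi$. The fields over $\widehat{\mathbb K}$ which kill $\pi$ form a space of dimension $d$ containing $\mathfrak L$, hence spanned by $\mathfrak L$. Thus $\xi_jh=0$ for all $j$. If $h$ had finite order $m\ge1$ in $\nu$, all $\nu$-derivatives of its initial form would vanish, which is impossible. ∎

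**Proposition 6.2.** *Under (a), (b) or (c), there is a Nash germ $\beta:(U,o)\to(\mathbb C^e,0)$, $e\ge0$, made of first integrals, such that every element of $\widehat{\mathcal C}$ is algebraic over $\mathbb C[[\beta]][u]$.*

*Proof.* If $c=0$, then $\widehat{\mathcal C}=\mathbb C$. So let $c\ge1$ and $h\in\widehat{\mathcal C}$.

*Case (a).* Take $\beta=\pi$. For a generic subspace $T$ of dimension $c$, we have $h\in\mathcal O_T$ and $\pi|_T$ is finite. The Jacobian of $\pi|_T$ is then not identically zero, and $h|_T$ is algebraic over $\mathbb C[[\pi|_T]]$. So $P(\pi,h)$ vanishes on $T$ for some nonzero $P\in\mathbb C[[b]][S]$. By Lemma 6.1, $P(\pi,h)=0$.

*Case (b).* Here $c=1$. By (5.2), there is a nonconstant $\pi=p/q\in\mathcal C$, with $p,q$ coprime in $\mathbb C\langle u\rangle$. If $p$ or $q$ is a unit, then $\pi$ or $1/\pi$, minus a constant, satisfies (a).

Otherwise $\{p=q=0\}$ has codimension two. Choose a plane $T$ which meets this germ only at $0$ and such that $h\in\mathcal O_T$. Resolve the indeterminacy of $\pi|_T$ by point blow-ups. Then $\pi$ is nonconstant on some exceptional curve. In a standard chart $(\varepsilon,\tau)$ in which this curve is $\{\varepsilon=0\}$, the blow-down map is polynomial and divisible by $\varepsilon$. It therefore embeds the formal meromorphic functions on $T$ in $\mathbb C(\tau)((\varepsilon))$, and
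$$\pi|_T=\pi_0(\tau)+O(\varepsilon),\qquad\pi_0'\ne0.$$

Let $F\in\widehat{\mathcal C}\cap\mathcal O_T$, with $F|_T=F_m(\tau)\varepsilon^m+\cdots$ and $F_m\ne0$. Since $c=1$, we have $dF\wedge d\pi=0$. This gives $mF_m\pi_0'=0$, so $m=0$.

In particular $h|_T=h_0(\tau)+O(\varepsilon)$, with $h_0$ rational. Choose a nonzero complex polynomial $P$ with $P(\pi_0,h_0)=0$. The restriction of $P(\pi,h)$ to $T$ is $O(\varepsilon)$, hence zero by the preceding paragraph. Lemma 6.1 gives $P(\pi,h)=0$. So $h$ is algebraic over $\mathbb C(u)$, and we take $e=0$.

*Case (c).* Since $d\ge s$, we have $c\le\operatorname{codim}A$. Only the case $c=\operatorname{codim}A=2$ remains. Then $d=s$, so $L_1,\dots,L_s$ span an involutive distribution. If $\tau$ ranges over a plane transverse to it, the map
$$(t,\tau)\mapsto\exp(t_sL_s)\circ\cdots\circ\exp(t_1L_1)(\tau)$$
is a Nash chart in which the leaves are $\{\tau=\text{const}\}$. Thus (a) holds with $\pi=\tau$. ∎

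## §7. Formal equivalences and algebraic equivalences

*Proof of Theorem 2.3.* Take $\beta$ from Proposition 6.2. Being a first integral, it depends only on $k$. Put
$$\mathcal R=\big(\mathbb C[[b]][u]\big)^h\big/\big(b-\beta(u)\big),$$
the henselization being taken at the origin. This is an excellent Henselian local ring with completion $\mathbb C[[u]]$. It is algebraically closed in $\mathbb C[[u]]$, by Theorem 3.2(1), because a nonzero polynomial has only finitely many roots there. By Theorem 2.2 and Proposition 6.2, all the $J_l$ have their components in $\mathcal R$.

Apply §4 to $g=f\circ\mu$, with $V=Y$. By Lemma 4.2, $\sigma$ has its components in $\mathcal R$. Henselization commutes with quotients and filtered unions, so each element of $\mathcal R$ is a Nash function of $u$ and of finitely many series in $\beta$. Setting $z=0$, we get
$$\sigma(k)=\Theta\big(k,\Lambda(\beta(k))\big),\tag{7.1}$$
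with $\Theta(k,\lambda)$ algebraic, $\Lambda(b)$ formal and $\Lambda(0)=0$.

Let $G_i(u,\lambda)$ be the following finitely many algebraic series:

- generators of $I$, evaluated at $(k,\Theta(k,\lambda))$;
- the components of $\frac{\partial}{\partial y_j}\big[E(z,k,\Theta(k,\lambda))\big]$, computed with $\lambda$ fixed.

The fields $\partial/\partial y_j$ kill both $g$ and $\beta$. Hence (4.1) and (7.1) give $G_i(u,\Lambda(\beta(u)))=0$. There are thus formal series $W_{ij}$ with
$$G_i(u,\Lambda(b))=\sum_j\big(b_j-\beta_j(u)\big)W_{ij}(b,u).\tag{7.2}$$
Theorem 3.2(2) provides an algebraic solution $\Lambda^*(b)$, $W^*(b,u)$ of (7.2), with $\Lambda^*\equiv\Lambda$ modulo $(b)^{N+1}$.

Put $\sigma^*(k)=\Theta(k,\Lambda^*(\beta(k)))$. This is a Nash section of $H$, congruent to $\sigma$ modulo $(k)^{N+1}$. It defines a Nash map $g^*$ to $Y$ on a connected neighbourhood of the *whole* fibre $U_0$, and $g^*$ agrees with $f\circ\mu$ to order $N$ along $U_0$. By the second group of equations, $dg^*$ vanishes on $\ker d\mu$ near $o$. By the identity principle, it does so everywhere.

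At each $p\in U_0$ we therefore have $g^*=F_p\circ\mu$ for a unique Nash germ $F_p$ at $\mu(p)$. Since $\mu:U_0\to A$ is an isomorphism, these germs form a section over $A$ of the sheaf of maps to $Y$. Such a section extends to a map $F$ on a neighbourhood of $A$. Composing with local sections of $\mu$ which send $A$ into $U_0$, we see that $F$ agrees with $f$ to order $N$. ∎

## §8. Free rational curves attached to a group action

The rest of the paper proves Theorem 2.5, with independent notation. A *class* of functions or maps means one of the three classes: formal, holomorphic, Nash.

Let $\Delta_1,\dots,\Delta_p$ be commuting locally nilpotent polynomial vector fields on $\mathbb C^m$ which vanish at $0$. They define an algebraic action $(\tau,\omega)\mapsto\tau\cdot\omega$ of $\mathbb C^p$. Glue two copies of $\mathbb C\times\mathbb C\times\mathbb C^m$ over $\zeta\ne0$ by
$$\zeta'=\zeta^{-1},\qquad\eta'=\zeta^{-p-1}\eta,\qquad\omega'=(\eta\zeta^{-1},\dots,\eta\zeta^{-p})\cdot\omega.\tag{8.1}$$
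The result $X_\Delta$ is smooth and rational. It is affine over $\mathbb P^1$, hence quasi-projective. The curve $A=\{\eta=0,\ \omega=0\}$ has normal bundle $\mathcal O(p+1)\oplus\mathcal O^m$. If the $\Delta_a$ have rational coefficients, resolution of singularities makes $X_\Delta$ an open subset of a smooth projective variety over $\mathbb Q$.

**Lemma 8.2.** *In each class, the functions on $X_\Delta$ along $A$ are exactly the series $h(\omega)$ killed by all the $\Delta_a$.*

*Proof.* Such series are compatible with (8.1). Conversely, let a function be given by $h$ and $h'$ in the two charts. For $\lambda(\zeta)=\sum_{j=0}^{p+1}\lambda_j\zeta^j$, write
$$\zeta^{-a}\lambda(\zeta)=\tau_a^+(\zeta)+\tau_a^-(\zeta),$$
with $\tau_a^+$ polynomial and $\tau_a^-(\infty)=0$. The formulas
$$\eta=\lambda(\zeta),\qquad\omega=(-\tau^+(\zeta))\cdot\omega_0,\qquad\omega'=\tau^-(\zeta)\cdot\omega_0$$
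define a family of deformations of $A$. On it, our function becomes a series in $(\lambda,\omega_0)$ whose coefficients are holomorphic on $\mathbb P^1$, hence constant. So
$$h\big(\zeta,\lambda(\zeta),(-\tau^+(\zeta))\cdot\omega_0\big)=h'(0,\lambda_{p+1},\omega_0).$$
Taking $\lambda(\zeta)=\lambda_0$ shows that $h$ depends only on $\omega$. Taking $\zeta=0$ and $\lambda_{p+1}=0$, and noting that $\tau_a^+(0)=\lambda_a$, shows that $h$ is invariant. ∎

**Corollary 8.3.** *Fix a class. If two actions are conjugate by a change of coordinates of $(\mathbb C^m,0)$ in that class, the corresponding embeddings are equivalent in that class. If the embeddings are equivalent, the spaces of linear parts of invariant series of that class have the same dimension.*

*Proof.* A conjugacy $\Phi$ gives the map $(\zeta,\eta,\omega)\mapsto(\zeta,\eta,\Phi(\omega))$ in both charts. By Lemma 8.2, the dimension in question is that of the space of differentials, at any point of $A$, of the functions along $A$. ∎

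## §9. Roberts' invariants and their growth

On $\mathbb C[x_1,x_2,x_3,y_1,y_2,y_3,v]$, consider
$$\delta=\sum_{i=1}^3x_i^3\partial_{y_i}+(x_1x_2x_3)^2\partial_v.$$
The existence of invariants $x_1v^n+\cdots$ is due to Roberts [22]. We construct them by a closed formula, because we also need a bound. The symbol $O(x^j)$ denotes terms of total degree at least $j$ in $x$.

**Lemma 9.1.** *There are polynomials $R_n$, homogeneous of degree $n$ in $(y,v)$, with*
$$\delta R_n=0,\qquad R_n=x_1v^n-n\,x_2^2x_3^2y_1v^{n-1}+O(x^7).$$
*For some $C,\varepsilon>0$, they satisfy $|R_n|\le C\,n!$ when $|x_i|\le1$ and $|y_i|,|v|\le\varepsilon$.*

*Proof.* The Laurent polynomials $w_i=v-(x_1x_2x_3)^2x_i^{-3}y_i$ are killed by $\delta$. For $\{i,j,k\}=\{1,2,3\}$, put $\xi=w_i-w_j$ and $\chi=w_i-w_k$. Define a derivation $\partial$ of $\mathbb C[w_1,w_2,w_3]$ by $\partial w_i=-\xi\chi$. Then $\partial\xi=\xi(\xi-2\chi)$ and $\partial\chi=\chi(\chi-2\xi)$, whence
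$$\partial^2w_i=\xi\chi(\xi+\chi),\qquad\partial^3w_i=-6(\partial w_i)^2.\tag{9.2}$$
Along $x_j=0$, the function $w_i$ is regular, $\xi$ has a simple pole and $\chi$ has a double zero. By (9.2), all the $\partial^lw_i$ are regular along $x_j=0$ for $j\ne i$.

Put $E_n=(\partial+w_1)^n1$ and $R_n=x_1E_n$. As a polynomial in the $\partial^lw_1$, the function $E_n$ is regular along $x_2=0$ and along $x_3=0$. Let $\mathcal A$ be the algebra generated by all the $\partial^lw_2$ and $\partial^lw_3$. Its elements are regular along $x_1=0$. The identity
$$(\partial+w_1)w_1=(w_2+w_3)w_1-w_2w_3$$
shows that $\mathcal A+\mathcal Aw_1$ is stable under $\partial+w_1$. So $E_n$ has at most a simple pole along $x_1=0$, and $R_n$ is a polynomial killed by $\delta$.

Since $E_n$ is homogeneous of degree $n$ in $w$, a term of $R_n$ of degree $l$ in $y$ has degree $1+3l$ in $x$ and $n-l$ in $v$. At $y=0$, the $w_i$ all equal $v$, and $E_n=v^n$. For $l=1$, only $y_1$ can occur without a pole, and $\delta R_n=0$ forces the coefficient $-n$.

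Finally, if $w$ is small, the integral curve $w(\tau)$ of $\partial$ starting at $w$ is defined and uniformly bounded for $|\tau|\le1$. The $n$-th derivative at $0$ of $\exp\int_0^\tau w_1$ is $E_n(w)$. Cauchy's inequalities give the bound for $|x_i|=1$, and the maximum principle extends it to $|x_i|\le1$. ∎

Now take variables $v=(v_a)$ and $y=(y_{ia})$, with $1\le a\le p$ and $1\le i\le3$, and variables $t,x_2,x_3$. Put
$$D_a=t^{12}\partial_{y_{1a}}+x_2^3\partial_{y_{2a}}+x_3^3\partial_{y_{3a}}+t^{11}x_2^2x_3^2\partial_{v_a}.\tag{9.3}$$

**Lemma 9.4.** *For each $g\in\mathbb C[[v]]$ there are formal series $P(g)$ and $Q(g)$, killed by all the $D_a$, such that*
$$P(g)\equiv x_2^2x_3^2\sum_ay_{1a}\,\partial_{v_a}g,\qquad Q(g)\equiv x_2\,g\pmod t.$$
*They converge if $g$ is entire of exponential type.*

*Proof.* Write $\lambda\cdot v=\sum_a\lambda_av_a$ and $(\lambda\cdot y)_i=\sum_a\lambda_ay_{ia}$. Define $B(v^\nu)$ by comparing the coefficients of $\lambda^\nu$ in
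$$B\big((\lambda\cdot v)^n\big)=R_n(x,\lambda\cdot y,\lambda\cdot v).$$
As $B(v^\nu)$ is homogeneous of degree $|\nu|$ in $(y,v)$, the linear map $B$ extends to $\mathbb C[[v]]$. Its values are killed by the fields $\delta_a=\sum_ix_i^3\partial_{y_{ia}}+(x_1x_2x_3)^2\partial_{v_a}$, and
$$B(g)=x_1g-x_2^2x_3^2\sum_ay_{1a}\partial_{v_a}g+O(x^7).$$
Exchanging the indices $i=1$ and $i=2$ gives invariants $B'(g)=x_2g+O(x^4)$.

Substitute $(t^5,tx_2,tx_3)$ for $(x_1,x_2,x_3)$. This turns $\delta_a$ into $t^3D_a$. After this substitution, $P(g)=-t^{-4}B(g)$ and $Q(g)=t^{-1}B'(g)$ are the required series.

For $|x_i|\le1$ and $|y_{ia}|,|v_a|\le\varepsilon'$, Lemma 9.1 and Cauchy's inequalities in $\lambda$ give
$$|B(v^\nu)|\le C\,|\nu|!\,(p\varepsilon'/\varepsilon)^{|\nu|}.$$
The coefficients of a function of exponential type satisfy $|g_\nu|\le C_1^{|\nu|+1}/|\nu|!$. So $B(g)$ converges for small $\varepsilon'$, and likewise $B'(g)$. ∎

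For a monomial $M$ in $(t,x_2,x_3,y)$, let $[M]F\in\mathbb C[[v]]$ denote its coefficient in a series $F$. This operation preserves each of the three classes. If $D_aF=0$, then
$$\partial_{v_a}[1]F=0,\qquad[x_2x_3^2y_{1a}]F=0,\qquad[x_2^2x_3^2y_{1a}]F=-\partial_{v_a}[t]F.\tag{9.5}$$
These identities express the vanishing of the coefficients of $t^{11}x_2^2x_3^2$, $t^{12}x_2x_3^2$ and $t^{12}x_2^2x_3^2$ in $D_aF$.

## §10. Necessity of a hypothesis on the first integrals

Let $\alpha_k=\sum_a\alpha_{ka}(v)\,dv_a$, $0\le k\le r$, be polynomial one-forms over $\mathbb Q$, with $\alpha_1,\dots,\alpha_r$ linearly independent over $\mathbb C$. Consider the equation
$$dg=\alpha_0+\sum_{k=1}^rf_k\alpha_k\tag{10.1}$$
in the unknown series $g(v)$ and $f_k(v)$. Put
$$m_0=x_2^2x_3^2\sum_ay_{1a}\alpha_{0a},\qquad m_k=x_2x_3^2\sum_ay_{1a}\alpha_{ka}\quad(k\ge1).$$
By (9.3), each $n_{ka}=t^{-1}D_am_k$ is a polynomial. With new variables $q,s_0,\dots,s_r$, define
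$$\Delta_a=D_a-q\sum_{k=0}^rn_{ka}\partial_{s_k},\qquad\Delta'_a=D_a-q\sum_{k=1}^rn_{ka}\partial_{s_k}.$$
Each family commutes, since $D_an_{kb}=D_bn_{ka}$. The fields are triangular, hence locally nilpotent, and they vanish at the origin of $\mathbb C^{4p+r+5}$. Section 8 gives embeddings $(X,A)$ and $(X',A')$ of dimension $4p+r+7$.

**Proposition 10.2.** **(1)** *If (10.1) has a formal solution, the two embeddings are formally equivalent. If it has an entire solution of exponential type, they are holomorphically equivalent.*

**(2)** *If they are equivalent in one of the three classes, then (10.1) has a solution in that class.*

*Proof.* (1) By Lemma 9.4 and (10.1), the quotient
$$\psi=t^{-1}\Big(m_0+\sum_{k\ge1}Q(f_k)m_k-P(g)\Big)$$
is a power series. It satisfies $D_a\psi=n_{0a}+\sum_{k\ge1}Q(f_k)n_{ka}$. Therefore
$$S=s_0+\sum_{k\ge1}Q(f_k)s_k+\psi q$$
is killed by every $\Delta_a$. Replacing the coordinate $s_0$ by $S$ conjugates $\Delta$ to $\Delta'$. This change of coordinates converges if the solution has exponential type. Now apply Corollary 8.3.

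(2) Fix a class in which (10.1) has no solution. Let $\mathcal V$ be the space of linear parts of the $D$-invariant series of that class in $(t,x_2,x_3,y,v)$. The linear parts of the $\Delta'$-invariants include $\mathcal V\oplus\mathbb Cq\oplus\mathbb Cs_0$. By Corollary 8.3, it suffices to show that those of the $\Delta$-invariants lie in $\mathcal V\oplus\mathbb Cq$.

The $\Delta_a$ preserve the degree in $(s,q)$. So the part of degree zero of a $\Delta$-invariant is $D$-invariant, and its part $\sum_k\varphi_ks_k+\psi q$ of degree one satisfies
$$D_a\varphi_k=0,\qquad D_a\psi=\sum_k\varphi_kn_{ka}.$$
Hence $\Omega=\sum_k\varphi_km_k-t\psi$ is $D$-invariant. We must prove that all the $\varphi_k(0)$ vanish.

By the first identity of (9.5), $[1]\varphi_k$ is the constant $c_k=\varphi_k(0)$. The second, applied to $\Omega$, gives $\sum_{k\ge1}c_k\alpha_k=0$, so $c_k=0$ for $k\ge1$. The third gives
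$$-d\big([t]\Omega\big)=c_0\alpha_0+\sum_{k\ge1}\big([x_2]\varphi_k\big)\alpha_k.$$
If $c_0\ne0$, division by $c_0$ yields a solution of (10.1) in our class. So $c_0=0$. ∎

*Proof of Theorem 2.5.* In (1) and (2) we take $p=2$ and $r=1$. This gives the stated dimension and normal bundle, and we compactify as in §8.

**(1)** Let $\alpha_0=v_1\,dv_2$ and $\alpha_1=v_1^2\,dv_2-v_2\,dv_1$. Euler's divergent series
$$\epsilon(v_1)=\sum_{n\ge0}(-1)^nn!\,v_1^{n+1}$$
is the only formal solution of $v_1^2\epsilon'+\epsilon=v_1$. The pair $g=v_2\epsilon$, $f_1=-\epsilon'$ solves (10.1).

Conversely, contract (10.1) with the field $v_1^2\partial_{v_1}+v_2\partial_{v_2}$, which annihilates $\alpha_1$. This gives $v_1^2\partial_{v_1}g+v_2\partial_{v_2}g=v_1v_2$. So the coefficient of $v_2$ in any solution $g$ is $\epsilon$, and no solution converges. Proposition 10.2 gives (1).

**(2)** Let $\alpha_0=dv_2+v_2\,dv_1$ and $\alpha_1=v_1\alpha_0$. Then $g=v_2e^{v_1}$, $f_1=(e^{v_1}-1)/v_1$ is a solution of exponential type.

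Every solution satisfies $\partial_{v_1}g=v_2\partial_{v_2}g$ and $\partial_{v_2}g(0)=1$. So the coefficient of $v_2$ in $g$ is $e^{v_1}$, and no solution is algebraic. Proposition 10.2 gives (2).

**(3)** Given $F\in\mathbb Z[T_1,\dots,T_n]$, form the operator
$$\mathcal D=\prod_i(1-z_i)\cdot F(z_1\partial_1,\dots,z_n\partial_n)=\sum_{|\nu|\le N}\ell_\nu(z)\,\partial^\nu.$$
For $h=\sum h_\nu z^\nu$, the equation $\mathcal Dh=1$ says that $F(\nu)h_\nu=1$ for all $\nu$. It is formally solvable exactly when $F$ has no zero in $\mathbb N^n$. By Matiyasevich's theorem [16], this property of $F$ is undecidable.

It remains to put the equation in the form (10.1). Take variables $v=(z,(\lambda_\nu)_{|\nu|\le N},\theta_1,\theta_2)$, and set
$$\alpha_0=-\theta_1\,d\theta_2,\qquad\alpha^\nu=d\lambda_\nu+\sum_{i:\,\nu_i\ge1}\lambda_{\nu-e_i}\,dz_i+\ell_\nu\,\theta_1\,d\theta_2\quad(|\nu|\le N+1),$$
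where $\lambda_\nu=\ell_\nu=0$ for $|\nu|=N+1$. The $\alpha^\nu$ are linearly independent over $\mathbb C$, and they serve as $\alpha_1,\dots,\alpha_r$.

If $\mathcal Dh=1$, then $g=\sum\lambda_\nu\partial^\nu h$ and $f_\nu=\partial^\nu h$ solve (10.1). Conversely, any solution satisfies, for $|\nu|\le N$,
$$\partial_{\lambda_\nu}g=f_\nu,\qquad\partial_{z_i}g=\sum_{|\kappa|\le N}\lambda_\kappa f_{\kappa+e_i},\qquad\partial_{\theta_1}g=0,\qquad\partial_{\theta_2}g=\theta_1\Big(\sum_\kappa\ell_\kappa f_\kappa-1\Big).$$
The last two equations force $\sum\ell_\kappa f_\kappa=1$. The first two give $\partial_{z_i}f_\nu=f_{\nu+e_i}$ at $\lambda=0$. So $h=f_{(0,\dots,0)}|_{\lambda=\theta=0}$ satisfies $\mathcal Dh=1$.

The charts (8.1) are computable from $F$. By Proposition 10.2, the two embeddings are formally equivalent exactly when $F$ has no zero in $\mathbb N^n$. ∎

## References

[1] V. I. Arnold, *Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves*, Funct. Anal. Appl. 10 (1976).

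[2] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).

[3] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real Submanifolds in Complex Space and Their Mappings*, Princeton Univ. Press, 1999.

[4] M. Commichau, H. Grauert, *Das formale Prinzip für kompakte komplexe Untermannigfaltigkeiten mit 1-positivem Normalenbündel*, Ann. of Math. Studies 100 (1981).

[5] J. Denef, L. Lipshitz, *Power series solutions of algebraic differential equations*, Math. Ann. 267 (1984).

[6] S. Filip, V. Tosatti, *Nonlinearizable embeddings of elliptic curves in rational surfaces*, arXiv:2605.04160.

[7] D. Gieseker, *On two theorems of Griffiths about embeddings with ample normal bundle*, Amer. J. Math. 99 (1977).

[8] H. Grauert, *Über Modifikationen und exzeptionelle analytische Mengen*, Math. Ann. 146 (1962).

[9] A. Grothendieck, *Techniques de construction et théorèmes d'existence en géométrie algébrique IV : les schémas de Hilbert*, Séminaire Bourbaki, exp. 221 (1961).

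[10] A. Hirschowitz, *On the convergence of formal equivalence between embeddings*, Ann. of Math. 113 (1981).

[11] J. Hong, J.-M. Hwang, *Generalized Tanaka prolongation and convergence of formal equivalence between embeddings*, arXiv:2408.15537.

[12] J.-M. Hwang, *An application of Cartan's equivalence method to Hirschowitz's conjecture on the formal principle*, Ann. of Math. 189 (2019).

[13] J.-M. Hwang, *Formal principle with convergence for rational curves of Goursat type*, arXiv:2404.05941.

[14] J.-M. Hwang, N. Mok, *Cartan–Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1*, J. Math. Pures Appl. 80 (2001).

[15] I. Kossovskiy, R. Shafikov, *Divergent CR-equivalences and meromorphic differential equations*, J. Eur. Math. Soc. 18 (2016).

[16] Yu. Matiyasevich, *Enumerable sets are Diophantine*, Soviet Math. Dokl. 11 (1970).

[17] J. Merker, *Étude de la régularité analytique de l'application de symétrie CR formelle*, arXiv preprint, May 2000.

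[18] F. Meylan, N. Mir, D. Zaitsev, *Approximation and convergence of formal CR-mappings*, Int. Math. Res. Not. 2003, no. 4.

[19] N. Mir, *Algebraic approximation in CR geometry*, J. Math. Pures Appl. 98 (2012).

[20] J. V. Pereira, O. Thom, *On the formal principle for curves on projective surfaces*, Math. Ann. 381 (2021).

[21] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).

[22] P. Roberts, *An infinitely generated symbolic blow-up in a power series ring and a new counterexample to Hilbert's fourteenth problem*, J. Algebra 132 (1990).

[23] G. Rond, *Artin approximation*, J. Singul. 17 (2018).
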